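\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ordRes}{ordRes}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fb}{\mathfrak{b}}
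\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}
\title{A Dynamical Criterion for Good Reduction on Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an endomorphism of $\PP^N$ of degree $d\geq 2$ over a non-Archimedean field whose residue characteristic is zero or large. We show that $f$ has potential good reduction if and only if its entropy and the sum of its Lyapunov exponents both vanish, and if and only if it extends to some projective model, however singular. The proof uses a function which behaves like a log discrepancy and is minimized at the atom of the equilibrium measure; we also show that the normalized resultants of the iterates $f^n$ converge to it. An example shows that the criterion fails in residue characteristic $2$.
\end{abstract}
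\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field, complete for a non-trivial non-Archimedean absolute value. Write $\cO_K$ for its valuation ring, $k$ for its residue field, and $p\geq 0$ for the characteristic of $k$. We study an endomorphism $f$ of $\PP^N_K$, given by forms of degree $d\geq 2$, acting on the Berkovich projective space $\bP$. It has \emph{potential good reduction} if some $\PGL_{N+1}(K)$-conjugate extends to an endomorphism of $\PP^N_{\cO_K}$.

When $N=1$ this property can be read off from the dynamics. Favre and Rivera-Letelier showed that it is equivalent to the vanishing of the topological entropy, to the vanishing of the entropy of the equilibrium measure $\mu_f$, and to the presence of an atom in $\mu_f$ (\cite{FRL} Th\'eor\`eme E).

The problem of finding such a criterion in higher dimension was taken up by Favre, Truong and Xie. They say that a map has good reduction if it extends to \emph{some} flat projective model over $\cO_K$. They prove that this forces zero entropy, and conjecture the converse for polarized endomorphisms (\cite{FTX} Theorem B and Conjecture 1). Two difficulties appear when $N\geq 2$. First, a model has to be built from a single point of $\bP$, which is a finite generation problem. Second, $\PP^N$ has singular degenerations with irreducible special fibre, so it is unclear whether the two notions of good reduction agree. We know of no earlier converse for general endomorphisms of $\PP^N$ with $N\geq2$.

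Our main result gives a criterion in every dimension. Let $L(f)$ be the sum of the Lyapunov exponents of $\mu_f$. A point of $\bP$ is \emph{divisorial} if its residue field has transcendence degree $N$ over $k$; for $N=1$ these are the type II points.

\begin{thm}\label{thm:main}
There is an integer $p_0=p_0(N,d)\geq d^{N+1}$ such that, if $p=0$ or $p>p_0$, the following are equivalent.
\begin{itemize}
\item[{[A]}] $f$ has potential good reduction.
\item[{[B]}] $f$ extends to an endomorphism of some flat projective $\cO_K$-model of $\PP^N_K$.
\item[{[C]}] There is a divisorial point $x\in\bP$ with $f^{-1}(x)=\{x\}$.
\item[{[D]}] $\mu_f$ charges a divisorial point.
\item[{[E]}] $\htop(f)=0$ and $L(f)=0$.
\item[{[F]}] $h_{\mu_f}(f)=0$ and $L(f)=0$.
\end{itemize}
\end{thm}

\noindent Thus, in these residue characteristics, the conjecture of \cite{FTX} holds for endomorphisms of $\PP^N$ with $L(f)=0$, and the model can be taken to be projective space itself. We do not prove the conjecture as it is literally stated, since we keep the hypothesis $L(f)=0$ and treat only $\PP^N$. That hypothesis is a consequence of good reduction, however, so Theorem~\ref{thm:main} determines exactly which maps of zero entropy satisfy the conjecture's conclusion. The integer $p_0$ is not effective.

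Petsche, Szpiro and Tepper proved that an endomorphism of $\PP^N$ over the function field of a curve is isotrivial if it has potential good reduction at every place \cite{PST}. The implication [B]$\Rightarrow$[A] lets their theorem allow arbitrary special fibres:

\begin{cor}
Let $\mathcal{X}$ be flat and projective over a smooth complete complex curve, with generic fibre $\PP^N$. If an endomorphism of $\mathcal X$ over the curve has degree $d\geq2$ on the generic fibre, then it is isotrivial there.
\end{cor}

Our next result is an analogue of a theorem of Jacobs on Rumely's function $\ordRes_f$ \cite{Ru}. For $N=1$, he showed that the functions $\ordRes_{f^n}$, suitably normalized, converge at the rate $d^{-n}$ to the diagonal Arakelov-Green's function, whose minimum is attained on the barycenter of $\mu_f$ \cite{Ja}. For $N\geq2$ the resultant is defined only at the $\PGL_{N+1}(K)$-translates of the Gauss point $\zeta$. Its limit, on the other hand, makes sense at every divisorial point.

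\begin{thm}\label{thm:res}
There is a function $g_f$ on the divisorial points of $\bP$ with the following properties.
\begin{itemize}
\item[{[A]}] For $\gamma\in\GL_{N+1}(K)$,
$$\frac{\ordRes_{f^n}(\gamma)}{d^{Nn}(d^n-1)}=g_f(\gamma(\zeta))+O(d^{-n})\ .$$
\item[{[B]}] Suppose $p=0$ or $p>d^{N+1}$. If $x$ is a divisorial point with $f^{-1}(x)=\{x\}$, then $g_f$ attains its minimum at $x$.
\end{itemize}
\end{thm}

\noindent The use we make of $g_f$ is that its $n$th approximation $g_n$ (see Section~\ref{sect:res}) is, up to an additive constant, a log discrepancy function of the ideal generated by the coordinates of $f^n$. By Theorem~\ref{thm:res}[B], $x$ almost minimizes it for large $n$. This is what is needed to apply the finite generation theorem of \cite{BCHM}, and it produces a model. A separate argument with traces of derivations shows that the model is $\PP^N$.

Some restriction on $p$ is necessary:

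\begin{thm}\label{thm:ex}
There is an endomorphism of $\PP^2$ of degree $4$ over $\CC_2$ which satisfies conditions {\rm[B]} and {\rm[C]} of Theorem~\ref{thm:main}, and has zero entropy, but does not have potential good reduction.
\end{thm}

Several of our tools come from elsewhere. The function $\alpha$ of Section~\ref{sect:div} is a form of the weight function of \cite{MN} and the K\"ahler seminorm of \cite{Te}. Deducing finite generation from a small log discrepancy is a standard device in K-stability (see \cite{BLX}). Section~\ref{sect:rigid} is modelled on the theory of Frobenius-compatible ideals \cite{Sch}; trace maps of endomorphisms are used in a similar spirit in \cite{KT}, and total invariance of singular loci appears in \cite{BH}. The ultraproduct construction is that of \cite{Luo, FG, Yap}.

\subsection{Outline of the Paper}
Section~\ref{sect:conv} fixes notation. In Section~\ref{sect:res} we prove Theorem~\ref{thm:res}, along with a maximum principle for totally invariant points. Section~\ref{sect:entropy} passes from the entropy conditions to a divisorial point, and reduces Theorem~\ref{thm:main} to the case of a map over the function field of a complex curve. We construct the model in Section~\ref{sect:model}, and in Section~\ref{sect:rigid} we identify it and complete the proof of Theorem~\ref{thm:main}. Section~\ref{sect:ex} contains the example.

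\section{Conventions and Notation}\label{sect:conv}

\subsection{Lifts and Green's Functions}
Let $A=K[X_0,\dots,X_N]$. Let $\bA$ be the Berkovich affine space of dimension $N+1$, whose points $y$ are the multiplicative seminorms $|\cdot|_y$ on $A$ extending the absolute value of $K$ \cite{Ber}. The completed residue field at $y$ is $\cH(y)$. We write $\zeta$ for the Gauss norm and for its image in $\bP$. For a tuple or a matrix, $\|\cdot\|$ denotes the largest absolute value of an entry or coefficient.

A point of $\bA\setminus\{0\}$ is \emph{graded} if the seminorm of each polynomial is the largest seminorm of its homogeneous components. Every point of $\bP$ has graded lifts, and any two of them differ by a factor $\lambda^m$ on forms of degree $m$.

Fix a lift $F=(F_0,\dots,F_N)$ of $f$ which is \emph{normalized}, meaning $\|F\|=1$. Put
$$D=d^{N+1},\qquad \varphi(P)=P\circ F,\qquad J=\Jac F,\qquad J_n=\Jac F^n=\prod_{i<n}\varphi^i(J)\ ,$$
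where $\Jac$ is the Jacobian determinant with respect to $X_0,\dots,X_N$. Images and preimages of graded points under $F$ are graded, because $F$ acts on lines through the origin by $T\mapsto cT^d$.

We have $|\Res F|\,\|X\|_y^d\leq\|F\|_y\leq\|X\|_y^d$ for all $y\in\bA$. Hence the functions $G_n=d^{-n}\log\|F^n\|$ decrease to a function $G$ on $\bA\setminus\{0\}$, with $G\circ F=dG$ and
\begin{equation}\label{eq:green}
0\leq G_n-G\leq c_F\,d^{-n},\qquad c_F=\frac{-\log|\Res F|}{d-1}\ .
\end{equation}
The filled Julia set $K_F=\{G\leq0\}\cup\{0\}$ contains the unit polydisc and lies in the polydisc of radius $e^{c_F}$. For $y\in\bP$, let $\hat y$ be the graded lift with $G(\hat y)=0$. For a form $P$, put $\|P\|_y=|P|_{\hat y}$.

For $\gamma\in\GL_{N+1}(K)$, set $F^\gamma=\gamma^{-1}\circ F\circ\gamma$ and
$$\ordRes_f(\gamma)=(N+1)d^N\log\|F^\gamma\|-\log|\Res F^\gamma|\ \geq 0\ .$$
The map $f$ has potential good reduction exactly when this vanishes for some $\gamma$.

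\subsection{Characteristic Polynomials}
The ring $A$ is free of rank $D$ over $\varphi(A)$, with a homogeneous basis. Write the characteristic polynomial of $P\in A$ as
$$T^D+\sum_{i=1}^D\varphi(\sigma_i(P))\,T^{D-i}\ .$$
Then $\deg\sigma_i(P)\leq i\deg(P)/d$. If the $\sigma_i(P)$ are evaluated at $y\in\bA$, the absolute values of the roots are the numbers $|P|_{y'}$ for $y'\in F^{-1}(y)$, each with a positive multiplicity. A point $x$ is \emph{totally invariant} if $F^{-1}(x)=\{x\}$. By the above, this is equivalent to
\begin{equation}\label{eq:totinv}
|\sigma_i(P)|_x\leq|P|_x^i\quad(1\leq i\leq D),\qquad|\sigma_D(P)|_x=|P|_x^D\qquad\text{for all }P\in A\ .
\end{equation}
For the iterate $F^n$ we write $\sigma_i^{(n)}(P)$; its degree is at most $i\deg(P)/d^n$.

\subsection{Divisorial Points}\label{sect:div}
A point $y\in\bA$ is \emph{divisorial} if the residue field of $\cH(y)$ has transcendence degree $N+1$ over $k$. Such a point is a norm, its value group is $|K^\times|$, and its residue field is finitely generated. A graded lift of a divisorial point of $\bP$ is divisorial precisely when $\|X\|\in|K^\times|$ there.

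Rational functions $P=(P_0,\dots,P_N)$ are \emph{coordinates at $y$} if $|P_i|_y=1$ and their residues form a separating transcendence basis over $k$. Since $k$ is perfect, polynomial coordinates exist at every divisorial point.

\begin{lemma}\label{lem:coord}
Let $P$ be coordinates at a divisorial point $y\in\bA$.
\begin{enumerate}
\item[(A)] If $Q_0,\dots,Q_N$ are rational functions with $|Q_i|_y\leq1$, then $|\Jac Q|_y\leq|\Jac P|_y$. Equality holds if and only if the $Q_i$ are coordinates at $y$.
\item[(B)] There is a constant $C\geq1$ such that
\begin{equation}\label{eq:BW}
|Q|_\zeta\leq C^{\deg Q}\,|Q|_y\qquad\text{for all }Q\in A\ .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The map $P$ sends $y$ to $\zeta$. The field $\cH(\zeta)$ is stable (\cite{BGR} Section 5.3.2), the value groups agree, and the residue extension is separable. So $\cH(y)/\cH(\zeta)$ is unramified. The derivations $\partial/\partial P_j$ therefore preserve the valuation ring of $\cH(y)$ and reduce to the corresponding derivations of the residue field. Thus $\Jac Q/\Jac P=\det(\partial Q_i/\partial P_j)$ reduces to the Jacobian of the residues, which gives (A).

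For (B), take $P$ polynomial. Choose finitely many polynomials whose absolute values distinguish $y$ from the other points of the finite set $P^{-1}(\zeta)$. Let $z\in\cH(y)^{N+1}$ be the tautological point. On a small polydisc about $z$, these polynomials have constant absolute value and the $P_i$ have constant residue. So every point of the polydisc lies over $y$, and $|Q|_y$ is the Gauss norm of $Q$ on it. Expanding $Q$ about the origin gives (\ref{eq:BW}).
\end{proof}

By (A), the number $\alpha(y)=\log|\Jac P|_y$ does not depend on the coordinates. If $p=0$ or $p>D$, the residue extensions induced by $F$ are separable, so coordinates at $F(y)$ pull back to coordinates at $y$. The chain rule then gives
\begin{equation}\label{eq:chain}
\alpha(y)=\alpha(F(y))+\log|J|_y\ .
\end{equation}

\subsection{The Equilibrium Measure}
Let $\Lambda v(y)=d^{-N}\sum_{f(y')=y}\deg_{y'}(f)\,v(y')$ be the transfer operator on $\bP$. The equilibrium measure $\mu_f$ is the Radon probability measure attached to the metric $\|\cdot\|_y$ on $\cO(1)$. It is $f$-invariant and satisfies $\int\Lambda v\,d\mu_f=\int v\,d\mu_f$, and it equals $\delta_\zeta$ when $|\Res F|=1$ (see \cite{CL, Gi}).

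For a nonzero form $P$, the function $\log\|P\|$ is $\mu_f$-integrable, and
\begin{equation}\label{eq:mahler}
\left|\int\log\|P\|\,d\mu_f-\log|P|_\zeta\right|\leq C\deg P\ ,
\end{equation}
with $C$ depending only on $F$. This follows from the Mahler formula of \cite{CLT}, on comparing our metric with the standard one. When $|d|=1$, the sum of the Lyapunov exponents is
$$L(f)=\int\log\|J\|\,d\mu_f\ .$$

\section{Convergence of the Normalized Resultants}\label{sect:res}

Let $y\in\bP$ be divisorial, and let $y'$ be a divisorial graded lift. Define
\begin{equation}\label{eq:defg}
g_f(y)=r_F+\alpha(y')+(N+1)G(y'),\qquad r_F=\frac{-\log|\Res F|}{d^N(d-1)}\ .
\end{equation}
Rescaling $y'$ by $\lambda$ adds $\log\lambda$ to $G$ and subtracts $(N+1)\log\lambda$ from $\alpha$, so the choice of lift does not matter. For $N=1$ this is the diagonal Arakelov-Green's function of \cite{BR}. Let $g_n$ be the function obtained by replacing $G$ with $G_n$. By (\ref{eq:green}),
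\begin{equation}\label{eq:gn}
0\leq g_n-g_f\leq(N+1)c_F\,d^{-n}
\end{equation}
at all divisorial points. If $p=0$ or $p>D$, then (\ref{eq:chain}) becomes
\begin{equation}\label{eq:cocycle}
g_f(f(y))=g_f(y)-\log\|J\|_y\ .
\end{equation}

\subsection{Decomposition of the Resultant}
The following is an explicit form of Theorem~\ref{thm:res}[A]. As in \cite{Ja}, the three terms of the resultant are matched with the three terms of (\ref{eq:defg}).

\begin{prop}
For $\gamma\in\GL_{N+1}(K)$, put $\rho(\gamma)=\log(\|\gamma\|\,\|\gamma^{-1}\|)$. Then
$$\left|\frac{\ordRes_{f^n}(\gamma)}{d^{Nn}(d^n-1)}-g_f(\gamma(\zeta))\right|\leq\frac{(N+1)(c_F+\rho(\gamma))}{d^n-1}\ .$$
\end{prop}

\begin{proof}
Scale $\gamma$ so that $\|\gamma\|=1$, and let $y=\gamma(\zeta)\in\bA$. If $F'$ has degree $d'$, then $\Res(F\circ F')=\Res(F)^{(d')^N}\Res(F')^{d^{N+1}}$ (see \cite{Jou}). Applying this to iterates and to linear maps gives
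$$\frac{\ordRes_{f^n}(\gamma)}{d^{Nn}(d^n-1)}=r_F-\log|\det\gamma|+\frac{N+1}{d^n-1}\log\|\gamma^{-1}F^n\gamma\|\ .$$
The entries of $\gamma^{-1}X$ are coordinates at $y$, so the second term is $\alpha(y)$. In the third, $\log\|\gamma^{-1}F^n\gamma\|-d^nG_n(y)$ lies in $[0,\rho(\gamma)]$. By (\ref{eq:green}), $d^nG_n(y)-d^nG(y)\in[0,c_F]$ and $G(y)\in[-c_F,0]$. Hence $\log\|\gamma^{-1}F^n\gamma\|$ differs from $(d^n-1)G(y)$ by at most $c_F+\rho(\gamma)$.
\end{proof}

\subsection{A Maximum Principle}
The next two lemmas hold in every residue characteristic.

\begin{lemma}\label{lem:max}
Suppose $x\in\bA$ is totally invariant under an iterate of $F$ and satisfies an inequality of the form {\rm(\ref{eq:BW})}. Then $|P|_x=\max_{y\in K_F}|P|_y$ for all $P\in A$. In particular $x$ is graded.
\end{lemma}

\begin{proof}
Passing to the iterate does not change $K_F$, so assume $F^{-1}(x)=\{x\}$. Then $G(x)=0$ and $x\in K_F$. As $K_F$ is bounded, there is $C\geq 1$ with $|Q|_y\leq C^{\deg Q}|Q|_x$ for all $y\in K_F$ and $Q\in A$. Since $P$ is a root of its characteristic polynomial, (\ref{eq:totinv}) gives
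$$|P|_y\leq\max_i|\sigma_i^{(n)}(P)|_{F^n(y)}^{1/i}\leq C^{\deg(P)/d^n}|P|_x$$
for $y\in K_F$. Now let $n\to\infty$. The last assertion holds because $K_F$ is invariant under scalars of absolute value $1$ and $k$ is infinite.
\end{proof}

\begin{lemma}\label{lem:single}
Let $T$ be a finite nonempty set of divisorial points of $\bA$ with $F^{-1}(T)\subseteq T$, or of $\bP$ with $f^{-1}(T)\subseteq T$. Then $T$ is a single totally invariant point $x$. In the second case $\hat x$ is divisorial and totally invariant under $F$.
\end{lemma}

\begin{proof}
The map is surjective and $T$ is finite, so the map permutes $T$, and each point of $T$ is totally invariant under an iterate. In the first case, Lemmas~\ref{lem:coord}(B) and~\ref{lem:max} identify each point of $T$ with the supremum norm on $K_F$.

In the second case, let $x\in T$ have period $n$, and let $x'$ be its graded lift with $\|X\|_{x'}=1$. Then $F^n(x')$ is another graded lift of $x$, so $(d^n-1)G(x')=\log\|F^n\|_{x'}\in\log|K^\times|$. Hence $\hat x$ is divisorial, and the first case applies to the set of points $\hat x$.
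\end{proof}

\subsection{The Minimum of $g_f$}

\begin{proof}[Proof of Theorem~\ref{thm:res}{\rm[B]}]
By (\ref{eq:cocycle}) we have $\|J\|_x=1$. Lemma~\ref{lem:max} then gives $|J_n|\leq1$ on $K_F$ for all $n$. Let $P$ be polynomial coordinates at $\hat x$, and put $Q=\Jac P$. By the same lemma, $|P_i|\leq1$ on $K_F$.

Let $y\in K_F$ be divisorial. Every $y'\in F^{-n}(y)$ is a divisorial point of $K_F$, so (\ref{eq:chain}) and Lemma~\ref{lem:coord}(A) give
$$\alpha(y)\geq\alpha(y')\geq\log|Q|_{y'}\ .$$
Average this over $y'$ with multiplicities, and write $Q_n=\sigma^{(n)}_{D^n}(Q)$. Using (\ref{eq:BW}) at $y$ and then (\ref{eq:totinv}), we find
$$\alpha(y)\geq D^{-n}\log|Q_n|_y\geq D^{-n}\big(\log|Q_n|_{\hat x}-C_y\deg Q_n\big)\geq\log|Q|_{\hat x}-C_y\,d^{-n}\deg Q\ ,$$
where $C_y$ does not depend on $n$. Therefore $\alpha(y)\geq\alpha(\hat x)$. Any divisorial point of $\bP$ has divisorial graded lifts at which $G$ is negative and arbitrarily close to $0$. Applying the inequality to these lifts proves the theorem.
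\end{proof}

\section{From Entropy to a Divisorial Point}\label{sect:entropy}

\begin{defn}
A \emph{neutral point} of $F$ is a totally invariant point $x\in\bA$ which satisfies an inequality of the form (\ref{eq:BW}) and has $|J|_x=1$.
\end{defn}

The existence of a neutral point is invariant under conjugation. Theorem~\ref{thm:main} will follow from the next statement, whose proof is completed in Section~\ref{sect:rigid}.

\begin{thm}\label{thm:neutral}
There is an integer $p_0(N,d)\geq D$ such that, if $p=0$ or $p>p_0$ and $F$ has a neutral point, then $f$ has potential good reduction.
\end{thm}

\subsection{Maps of Zero Entropy}

\begin{prop}\label{prop:dirac}
If $h_{\mu_f}(f)=0$, then $\mu_f=\delta_x$ for some $x\in\bP$. If moreover $|d|=1$ and $L(f)=0$, then $\hat x$ is a neutral point.
\end{prop}

\begin{proof}
Let $\mathfrak B$ be the Borel $\sigma$-algebra. Zero entropy implies $f^{-1}\mathfrak B=\mathfrak B$ modulo $\mu_f$ (\cite{Wa} Corollary 4.14.3). The conditional expectation of an integrable function $v$ with respect to $f^{-n}\mathfrak B$ is $(\Lambda^nv)\circ f^n$. So $v=(\Lambda^nv)\circ f^n$ almost everywhere.

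Take $v=\log\|P\|$ for a nonzero form $P$ of degree $m$. Then $\Lambda^nv=D^{-n}\log\|P_n\|$, where $P_n=\sigma^{(n)}_{D^n}(P)$ is a form of degree $md^{Nn}$. We have $\log\|P_n\|\leq\log|P_n|_\zeta+c_F\deg P_n$ everywhere, so (\ref{eq:mahler}) gives
$$\Lambda^nv\leq\int v\,d\mu_f+(C+c_F)\,m\,d^{-n}\ .$$
Thus $v\leq\int v\,d\mu_f$ almost everywhere, and $v$ is almost everywhere constant. The functions $\|P\|$ are continuous and separate points, so the support of $\mu_f$ is a single point $x$.

Since $\Lambda v(x)=v(x)$ for all continuous $v$, we have $f^{-1}(x)=\{x\}$, and $\hat x$ is totally invariant. The estimate (\ref{eq:mahler}) gives (\ref{eq:BW}) for $\hat x$. Finally, $L(f)=\log|J|_{\hat x}$.
\end{proof}

\subsection{Enlarging the Field}
We use Robinson's theorem on algebraically closed non-trivially valued fields (see \cite{vdD}). In this theory every formula is equivalent to a Boolean combination of inequalities $|a|\leq|b|$ between integer polynomials in its free variables. In particular, all such fields of residue characteristic $0$ satisfy the same sentences. Potential good reduction is a first-order condition on the coefficients of $F$, so it is unaffected by extensions of such fields.

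Given a sequence of fields $K_i$ like $K$ and a non-principal ultrafilter $\omega$, let $K_\omega$ be the ring of bounded sequences $(a_i)$, modulo those with $\lim_\omega|a_i|=0$. It is an algebraically closed field with absolute value $\lim_\omega|a_i|$. Its value group is $\RR_{>0}$, since each $|K_i^\times|$ is dense, and a diagonal argument shows that it is spherically complete.

\begin{lemma}\label{lem:ultra}
If Theorem~\ref{thm:neutral} is false, then it has a counterexample over a spherically complete field with $p=0$ and value group $\RR_{>0}$.
\end{lemma}

\begin{proof}
Put $m(f)=\inf_\gamma\ordRes_f(\gamma)$. We first show that $m(f)=0$ implies potential good reduction. Choose $\gamma_i$ with $\ordRes_f(\gamma_i)\to0$, scaled so that $F^{\gamma_i}$ is normalized. Then $\gamma_i^{-1}(K_F)$ lies between the unit polydisc and a polydisc whose radius tends to $1$, so the $\gamma_i^{\pm1}$ are bounded. They define a matrix over the ultrapower of $K$ at which $\ordRes_f$ vanishes. Hence $f$ has potential good reduction over that field, and so over $K$.

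If the theorem is false, there are maps $f_i$ over fields $K_i$ which have neutral points $x_i$ and $m(f_i)>0$, with residue characteristics either all $0$ or tending to infinity. Raise the absolute value of $K_i$ to a power so that $m(f_i)=1$. Then conjugate so that a normalized lift $F_i$ has $|\Res F_i|\geq e^{-2}$. The $F_i$ define an endomorphism $F$ over $K_\omega$, whose residue characteristic is $0$. Since $\ordRes_f(\gamma)=\lim_\omega\ordRes_{f_i}(\gamma_i)\geq1$ for every $\gamma=(\gamma_i)$, it does not have potential good reduction.

By Lemma~\ref{lem:max}, $|P|_\zeta\leq|P|_{x_i}\leq e^{2\deg P}|P|_\zeta$ for every polynomial $P$ over $K_i$. So $\lim_\omega|\cdot|_{x_i}$ is a multiplicative norm satisfying (\ref{eq:BW}). The relations (\ref{eq:totinv}) and $|J|=1$ pass to the limit, so it is a neutral point.
\end{proof}

\subsection{Neutral Points are Divisorial}
This is where the condition $|J|_x=1$ enters.

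\begin{prop}\label{prop:divisorial}
Suppose $K$ is spherically complete, with $p=0$ and value group $\RR_{>0}$. Then every neutral point $x$ is divisorial.
\end{prop}

\begin{proof}
Write $|\cdot|=|\cdot|_x$ and $\cK=\Frac A$. The absolute value of $\varphi(\cK)$ has only one extension to $\cK$, and the value groups agree. As $p=0$, the residue extension has degree $D$. Choose $\xi\in\cK$ with $|\xi|=1$ whose residue generates it. Then
$$\Big|\sum_{i<D}\varphi(a_i)\xi^i\Big|=\max_i|a_i|\qquad(a_i\in\cK)\ .$$
The minimal polynomial $\chi(T)=T^D+\sum_{i<D}\varphi(b_i)T^i$ of $\xi$ has $|b_i|\leq1$ and $|\chi'(\xi)|=1$.

Let $B_l$ be the set of polynomials of degree at most $l$ and absolute value at most $1$. Express a homogeneous basis of $A$ over $\varphi(A)$ in terms of the $\xi^i$, and clear denominators. This gives a polynomial $Q_*$ with $|Q_*|=1$ and an integer $C$ such that every $P\in B_l$ can be written
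$$P=\sum_{i<D}\varphi(Q_i/Q_*)\,\xi^i,\qquad Q_i\in B_{l'},\qquad l'=\lfloor l/d\rfloor+C\ .$$
We may also assume that $Q_*$ and the $Q_*b_i$ lie in $B_C$. Differentiate this expression, using
$$d\xi=-\chi'(\xi)^{-1}\sum_i\xi^i\,d\varphi(b_i)\ .$$
It follows that $dP$ is a combination of the differentials $d\varphi(Q)$, $Q\in B_{l'}$, with coefficients of absolute value at most $1$.

Let $v_l$ be the maximum of $|\Jac(P_0,\dots,P_N)|$ over $P_i\in B_l$. It is attained, because our hypotheses on $K$ provide an orthonormal basis for the polynomials of degree at most $l$. Since $\Jac(\varphi Q)=J\cdot\varphi(\Jac Q)$, we obtain
$$v_l\leq|J|\,v_{l'}=v_{l'}\ .$$
For large $l$ we have $l'<l$, so the non-decreasing sequence $v_l$ is eventually constant. Choose $P_0,\dots,P_N$ attaining its final value. By Cramer's rule, $|\partial Q/\partial P_i|\leq|Q|$ for all $Q\in A$.

Suppose the residues of the $P_i$ satisfied a nonzero relation $\tilde q$ over $k$, chosen of least degree, and lift it to a polynomial $q$ of the same degree over $\cO_K$. Then $|q(P)|<1$, and so $|(\partial_iq)(P)|<1$ for all $i$. By minimality, all partial derivatives of $\tilde q$ vanish. This is impossible when $p=0$, so the residues are algebraically independent.
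\end{proof}

\subsection{Passing to a Curve}
Let $\FF$ be an algebraic closure of $\CC(t)$, with an extension of the $t$-adic absolute value. Berkovich spaces over $\FF$ are taken over its completion.

\begin{lemma}\label{lem:transfer}
If Theorem~\ref{thm:neutral} is false, there is a map over $\FF$ without potential good reduction whose lift $F$ has a totally invariant divisorial point $x\in\bA$. Moreover $x$ has polynomial coordinates defined over $\FF$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ultra} and Proposition~\ref{prop:divisorial}, such a map and such a point exist over some $K$ with $p=0$. Let $P$ be polynomial coordinates at $x$. Choose polynomials $Q_1,\dots,Q_s$ so that $x$ is the only point of $P^{-1}(\zeta)$ in the set $W=\{|Q_1|=\dots=|Q_s|=1\}$. Consider the following formula $\Xi(w)$, whose parameters are the coefficients of $F$, $P$ and the $Q_j$:
\begin{quote}
Some $z\in W$ has $P(z)=w$. Every $z$ with $F(z)\in W$ and $P(F(z))=w$ satisfies $z\in W$, $\|P(z)\|\leq1$, and $|\Jac P(z)|=|\Jac(P\circ F)(z)|$.
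\end{quote}
Take for $w$ a point of an algebraically closed valued extension field lying over $\zeta$. By Lemma~\ref{lem:coord}(A), in residue characteristic $0$, the formula $\Xi(w)$ says exactly that the set $T=W\cap P^{-1}(\zeta)$ is nonempty and $F^{-1}(T)\subseteq T$. In that case $P$ is dominant, so $T$ is a finite set of divisorial points.

Eliminate the quantifiers from $\Xi$. At such a point $w$, the absolute value of a polynomial is that of its largest coefficient. So the truth of $\Xi(w)$ is a first-order condition on the parameters. The sentence asserting that this condition holds for some $F,P,Q_j$ of the given degrees, with $\|F\|=1$, $\Res F\neq0$ and no potential good reduction, is true in $K$. It is therefore true in $\FF$. By Lemma~\ref{lem:single}, the resulting set $T$ is a single totally invariant point.
\end{proof}

\section{Construction of a Model}\label{sect:model}

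In this section and the next, $F$ is defined over $\FF$, and $x\in\bA$ is a totally invariant divisorial point with polynomial coordinates $P$ over $\FF$. We will show that $f$ has potential good reduction. By Lemma~\ref{lem:max}, $x$ is graded and is the supremum norm on $K_F$. By (\ref{eq:chain}), $|J|_x=1$.

Choose a finite extension $K_0$ of $\CC(t)$ containing the coefficients of $F$ and $P$. By Abhyankar's lemma we may enlarge it so that $x$ has value group $|K_0^\times|$ on $K_0(X)$. The valuation ring $\cO$ of $K_0$ is the local ring of a smooth complex curve $\mathcal B$ at a point $o$. We now let $t$ denote a uniformizer of $\cO$, and rescale so that $\log|t|=-1$. From here on $A=K_0[X_0,\dots,X_N]$, and
$$R=\bigoplus_{l\geq0}R_l=\{Q\in A:\ |Q|_x\leq1\}\ .$$

\begin{prop}\label{prop:fg}
The $\cO$-algebra $R$ is finitely generated.
\end{prop}

\begin{proof}
Fix $n$ with $d^n>(N+2)\max(1,4c_F)$. Shrink $\mathcal B$ so that it is affine with trivial canonical bundle, $t$ is regular and vanishes only at $o$, and $F$ has regular coefficients and defines a morphism away from $o$.

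The restriction of $x$ to $K_0(\PP^N)$ is a discrete valuation whose residue field has transcendence degree $N$. So there is a projective birational morphism $\cY\to\PP^N\times\mathcal B$, an isomorphism away from $o$, with the following properties:
\begin{itemize}
\item[-] $\cY$ is smooth, and its fibre $\sum m_iE_i$ over $o$ has simple normal crossings support;
\item[-] the component $E_0$ defines the restriction of $x$, so that $m_0=1$;
\item[-] the ideal generated by the coordinates of $F^n$ is invertible on $\cY$.
\end{itemize}
Let $H$ be the pullback of a hyperplane, and write $K_\cY\sim-(N+1)H+\sum k_iE_i$, where the $k_i$ are the discrepancies. Each $E_i$ gives a divisorial point of $\bP$ over $\FF$, taken below $x$ when $i=0$. Let $y_i$ be its graded lift with $\|X\|_{y_i}=1$. We write $g_f(y_i)$ and $g_n(y_i)$ for the values at the underlying point of $\bP$.

We first check that
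\begin{equation}\label{eq:discrep}
\alpha(y_i)=\frac{k_i+1}{m_i}-1\ .
\end{equation}
Say $|X_0|_{y_i}=1$, and put $z_j=X_j/X_0$. Let $\pi$ be a local equation of $E_i$. Let $h_1,\dots,h_N$ be functions on $\cY$ restricting to a transcendence basis of $\CC(E_i)$. Then $X_0,h_1,\dots,h_N$ are coordinates at $y_i$. Up to units at the generic point of $E_i$,
$$dt\wedge dh=\pi^{m_i-1}\,d\pi\wedge dh,\qquad dt\wedge dz=\pi^{k_i}\,d\pi\wedge dh\ .$$
So $\det(\partial h/\partial z)$ has order $m_i-1-k_i$ along $E_i$, which gives (\ref{eq:discrep}).

The coordinates of $F^n$ generate a base point free linear system on $\cY$, of class
$$d^n\Big(H+\sum m_iG_n(y_i)E_i\Big)\ .$$
Let $\Theta$ be $(N+2)/d^n$ times a general member, and put
$$\Delta=\Theta+\sum_i\delta_iE_i,\qquad\delta_0=0,\qquad\delta_i=\tfrac12\quad(i\neq0)\ .$$
By Bertini's theorem $(\cY,\Delta)$ is klt. The fibre $\sum m_iE_i$ is principal, so (\ref{eq:defg}) and (\ref{eq:discrep}) give
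$$K_\cY+\Delta\sim_\QQ H+\sum m_i\beta_iE_i,\qquad\beta_i=G_n(y_i)+g_n(y_i)-\frac{1-\delta_i}{m_i}+c\ ,$$
where $c$ is any rational number. Since $G(y_0)=-\log\|X\|_x$ is an integer, we can choose $c$ so that $\beta_0=G(y_0)$.

Now we use the convergence of the $g_n$ and the location of the minimum of $g_f$. For $i\neq0$, Theorem~\ref{thm:res}[B] gives $g_f(y_i)\geq g_f(y_0)$. Together with (\ref{eq:green}) and (\ref{eq:gn}), this yields
\begin{align*}
\beta_i-G(y_i)&=(G_n-G)(y_i)-(G_n-G)(y_0)+g_n(y_i)-g_n(y_0)+1-\frac1{2m_i}\\
&\geq\frac12-(N+2)c_F\,d^{-n}>0\ .
\end{align*}

The sections over $\cO$ of $l(H+\sum m_i\beta_iE_i)$ are the forms $Q$ of degree $l$ with $\log|Q|_{y_i}\leq l\beta_i$ for all $i$. For $i=0$ this says $|Q|_x\leq1$. That condition implies the others, because Lemma~\ref{lem:max} gives $\log|Q|_{y_i}-lG(y_i)\leq\log|Q|_x$. So these sections form $R_l$.

The divisor $K_\cY+\Delta$ is big over $\mathcal B$. By \cite{BCHM} Theorem 1.2, the relative section ring of $K_\cY+\Delta$ is finitely generated whenever $(\cY,\Delta)$ is a klt pair, projective over a quasi-projective base, with $K_\cY+\Delta$ relatively big and $\QQ$-Cartier. Hence a Veronese subring of $R$ is finitely generated. As $R$ is a domain, so is $R$.
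\end{proof}

\section{Rigidity of the Model}\label{sect:rigid}

The aim of this section is the following.

\begin{prop}\label{prop:rigid}
The ring $R$ is the polynomial ring over $\cO$ on a basis of $R_1$.
\end{prop}

We record what is known about $R$. It is normal, since it is the intersection of $A$ with a valuation ring. The ideal $tR$ is prime, and $R[1/t]=A$. By (\ref{eq:totinv}), $\varphi$ preserves $R$ and $R$ is integral over $\varphi(R)$. By Proposition~\ref{prop:fg} it is finite over $\varphi(R)$, so $F$ is a finite surjective self-map of $\Spec R$.

Let $\Tr_n:\Frac A\to\Frac A$ be the trace of $F^n$, normalized by $\Tr_n(\varphi^n(Q)h)=Q\Tr_n(h)$. Total invariance gives $|\Tr_nh|_x\leq|h|_x$, so $\Tr_n(R)\subseteq R$. Put
$$\Phi_n(Q)=\Tr_n(Q/J_n)\ .$$
This is a polynomial for $Q\in A$, because $J_n$ generates the different of $F^n$. Since $|J_n|_x=1$, we also have $\Phi_n(R)\subseteq R$. Note that $\Phi_n(J_n)=D^n$.

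\subsection{Lifting Derivations}
Consider the ideal
$$\fb=\{\delta(t):\ \delta\text{ is a $\CC$-derivation of }R\}\ ,$$
and let $V\subseteq\Spec R$ be its zero set. We will show that $V$ is empty.

\begin{lemma}\label{lem:b}
\begin{enumerate}
\item[(A)] The ideal $\fb$ is homogeneous, contains a power of $t$, and is not contained in $tR$.
\item[(B)] $\Tr_n(\fb)\subseteq\fb$ and $\Phi_n(\fb)\subseteq\fb$.
\item[(C)] $F^{-1}(V)=V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scalings $X\mapsto\lambda X$, $\lambda\in\CC^\times$, fix $t$, so $\fb$ is homogeneous. Extend $d/dt$ to $A$ by killing the $X_j$. Multiplying by a power of $t$ gives a derivation of the finitely generated algebra $R$, so $\fb$ contains a power of $t$. The special fibre $\Spec R/tR$ is reduced, so $R$ is smooth over $\cO$ at its generic point. Thus $d/dt$ lifts to the localization of $R$ at $tR$, and clearing denominators gives an element of $\fb$ outside $tR$. This proves (A).

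Let $\Psi$ be $\Tr_n$ or $\Phi_n$. Since $\Psi(\varphi^n(Q)h)=Q\Psi(h)$, the map $\Psi\circ\delta\circ\varphi^n$ is a derivation of $R$ whenever $\delta$ is one. It sends $t$ to $\Psi(\delta(t))$. This proves (B).

For (C), let $q$ be a closed point of the special fibre outside $V$. Choose $b\in\fb$ which equals $1$ at $q$ and vanishes at the other points of $F^{-1}(F(q))$. Compute $\Tr_1(b)$ as a sum of conjugates in a Galois closure. As $R$ is normal, the Galois group is transitive on the points above $F(q)$, and so the value of $\Tr_1(b)$ at $F(q)$ is a positive integer. By (B), $F(q)\notin V$. Hence $F^{-1}(V)\subseteq V$. The decreasing chain $F^{-n}(V)$ stabilizes, and surjectivity of $F$ gives equality.
\end{proof}

\subsection{Totally Invariant Primes}
The next lemma rules out degenerations such as the cone over an elliptic curve. It depends on the smoothness of the generic fibre.

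\begin{lemma}\label{lem:J}
Let $\fp\supsetneq tR$ be a homogeneous prime of $R$ with $F^{-1}(\fp)=\{\fp\}$. Then $J\in\fp$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the fraction field of $R/\fp$, and let $s=\dim R/\fp\leq N$. The finite endomorphism $\varphi$ of $R/\fp$ multiplies degrees by $d$, so comparing Hilbert series gives $[\kappa:\varphi(\kappa)]=d^s$. On the other hand, $R_\fp$ is finite over $\varphi(R_\fp)$, of rank $D>d^s$. By Nakayama's lemma, $\varphi(\fp)R_\fp\neq\fp R_\fp$. So $F$ is ramified at $\fp$.

Extend $\varphi|_\kappa$ to an automorphism $\tau$ of an algebraic closure $\bar\kappa$. Let $(S,\fm)$ be the completion of $R\otimes_\CC\bar\kappa$ at the tautological $\bar\kappa$-point above $\fp$. It is a normal domain of dimension $N+2$. The map $\varphi\otimes\tau$ induces a local endomorphism $\psi$ of $S$ which fixes $t$. Because $F$ is ramified at $\fp$, it is not surjective on $\fm/\fm^2$. Consider the ideal
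$$\fn=\{h\in S:\ \psi^n(h)\to0\ \text{$\fm$-adically}\}\ .$$
It contains no power of $t$.

We claim that $\fn\neq0$. The map $\psi$ is semilinear for the automorphism $\tau$. So each finite-dimensional space $S/\fm^l$ has a Fitting decomposition, into a part $N_l$ on which $\psi$ is nilpotent and a part on which it is bijective. These decompositions are compatible as $l$ varies, so the maps $N_{l+1}\to N_l$ are surjective. Since $N_2\neq0$, we get $\fn=\varprojlim N_l\neq0$.

Now suppose $J\notin\fp$, so that every $J_n$ is a unit of $S$. Write $\partial_j=\partial/\partial X_j$, and choose $c$ with $t^cX_j\in R$ and $t^c\partial_j(R)\subseteq R$ for all $j$. The entries $\partial_j\varphi^n(X_i)$ of the derivative of $F^n$ lie in $t^{-2c}R$, for every $n$. Put $\delta_i=t^{c(2N+1)}\partial_i$. The chain rule and Cramer's rule give elements $a_{ijn}\in R$ such that
$$J_n\,\psi^n(\delta_ih)=\sum_ja_{ijn}\,t^c\partial_j(\psi^nh)\ .$$
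This holds for $h\in R$, and hence for all $h\in S$ by linearity and continuity. A derivation maps $\fm^l$ into $\fm^{l-1}$, so $\delta_i(\fn)\subseteq\fn$ for all $i$.

Choose a minimal prime $\mathfrak q$ over $\fn$ with $t\notin\mathfrak q$. In a Noetherian $\QQ$-algebra, a derivation preserving an ideal preserves its minimal primes \cite{Sei}. So the $\delta_i$ descend to $S/\mathfrak q$. Since $\mathfrak q\neq0$, the domain $S/\mathfrak q$ is finite over a power series ring $\bar\kappa[[t,w_1,\dots,w_r]]$ with $r\leq N$. A derivation of $S/\mathfrak q$ which kills $\bar\kappa$ and $t$ is determined by its values on $w_1,\dots,w_r$. Hence $\delta_0,\dots,\delta_N$ are linearly dependent over $S/\mathfrak q$. But the matrix $(\delta_i(t^cX_j))$ is a power of $t$ times the identity, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Suppose $V\neq\emptyset$. By Lemma~\ref{lem:b}(C), $F$ permutes the components of $V$ of largest dimension. Replace $F$ by an iterate, and let $\fp$ be the generic point of one of these components, so that $F^{-1}(\fp)=\{\fp\}$. By Lemma~\ref{lem:b}(A), $\fp$ is homogeneous and strictly contains $tR$. Lemma~\ref{lem:J} gives $J\in\fp$, and therefore $J_n\in\fp^n$.

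Since $\fp$ is minimal over $\fb$, we have $J_n\in\fb R_\fp$ for large $n$. As $\fp$ is the only prime above itself, $R_\fp$ is obtained by inverting $\varphi^n(R\setminus\fp)$. So $\varphi^n(h)J_n\in\fb$ for some $h\notin\fp$. Lemma~\ref{lem:b}(B) now gives
$$D^nh=\Phi_n(\varphi^n(h)J_n)\in\fb\subseteq\fp\ ,$$
which is absurd. Thus $\fb=R$.

We obtain a derivation $\delta$ of $R$ with $\delta(t)=1$. Taking its component of degree $0$, we may assume that it preserves the grading. The free $\cO$-modules $\mathrm{Sym}^lR_1\subseteq R_l$ have the same rank and are both stable under $\delta$. If $a\in\cO$ is the determinant of the inclusion, passing to top exterior powers shows that $a^{-1}\,da/dt\in\cO$. In characteristic $0$ this forces $a$ to be a unit. Hence $R_l=\mathrm{Sym}^lR_1$ for all $l$.
\end{proof}

\subsection{Proof of the Criterion}

\begin{proof}[Proof of Theorem~\ref{thm:neutral}]
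If the theorem were false, Lemma~\ref{lem:transfer} would give a map without potential good reduction to which Proposition~\ref{prop:rigid} applies. In the linear coordinates given by a basis of $R_1$, the lift $F$ has coefficients in $\cO$. Since $R$ is finite over $\varphi(R)$, the reductions of its components have no nontrivial common zero. So $f$ has good reduction in these coordinates, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume [A], and choose coordinates in which $f$ has good reduction. Then [B] holds, and $\mu_f=\delta_\zeta$ gives [D]. By (\ref{eq:cocycle}), $L(f)=\log\|J\|_\zeta=0$. By \cite{FTX} Theorem B, $\htop(f)=0$. So [E] holds. The variational principle, which is valid on compact Hausdorff spaces (see \cite{FTX}), shows that [E] implies [F].

Assume [B]. The special fibre of the model has pure dimension $N$, and the points of $\bP$ reducing to its generic points form a finite nonempty set $T$ of divisorial points (see \cite{Ber} Section 2.4). A point of the special fibre which maps to a generic point has transcendence degree at least $N$, so is itself generic. Hence $f^{-1}(T)\subseteq T$, and Lemma~\ref{lem:single} gives [C].

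Assume [D]. By recurrence, the divisorial atom lies on a periodic cycle $T$. Every preimage of an atom is an atom, by the $\Lambda$-invariance of $\mu_f$, while $\mu_f(f^{-1}(T))=\mu_f(T)$. So $f^{-1}(T)=T$, and Lemma~\ref{lem:single} again gives [C].

Under [C], the point $\hat x$ is neutral by Lemma~\ref{lem:single}, Lemma~\ref{lem:coord}(B) and (\ref{eq:cocycle}). Under [F], there is a neutral point by Proposition~\ref{prop:dirac}. In both cases Theorem~\ref{thm:neutral} gives [A].
\end{proof}

\section{An Example: The Failure of the Criterion in Residue Characteristic 2}\label{sect:ex}

The example comes from Heron's formula, which in the form we need reads
\begin{equation}\label{eq:heron}
X^2Y^2-\big(XY-2s(X+Y)+2s^2\big)^2=4s(s-X)(s-Y)(X+Y-s)\ .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Let $K=\CC_2$, with homogeneous coordinates $a,b,c$ on $\PP^2$. Put $w=(ab-c^2)/4$, and define
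$$F(a,b,c)=\big(a^4,\ b^4,\ a^2b^2-2w(a^2+b^2)+2w^2\big)\ .$$
If $a=b=0$, the last component is $c^4/8$. So $F$ defines an endomorphism $f$ of degree $4$. Consider the graded ring
$$R=\cO_K[a,b,c,w]/(ab-c^2-4w),\qquad\deg w=2\ .$$
It is free over $\cO_K$, and $R\otimes K=K[a,b,c]$. Its reduction $k[a,b,c,w]/(ab-c^2)$ is a domain. Thus $\Proj R$ is a flat projective model of $\PP^2$, whose special fibre is the cone over a conic.

Taking $(X,Y,s)=(a^2,b^2,w)$ in (\ref{eq:heron}) gives
$$\varphi(w)=w(w-a^2)(w-b^2)(a^2+b^2-w)\in R\ ,$$
so $\varphi$ preserves $R$. The elements $\varphi(a)$, $\varphi(b)$, $\varphi(w)$ have no common zero on $\Proj R$: their vanishing forces $a=b=w=0$, and then $c=0$. Hence $f$ extends to $\Proj R$. This is [B], and $\htop(f)=0$ by \cite{FTX} Theorem B.

The ring $R$ is the unit ball of a graded multiplicative norm, whose image $x\in\bP$ reduces to the generic point of the special fibre. Our proof of [B]$\Rightarrow$[C] made no assumption on $p$, so $f^{-1}(x)=\{x\}$.

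If $f$ had potential good reduction, some point $\gamma(\zeta)$ would be totally invariant, and Lemma~\ref{lem:single} would give $\gamma(\zeta)=x$. For a Gauss norm, an orthonormal basis of linear forms has algebraically independent residues. But $a,b,c$ is an orthonormal basis for the norm defined by $R$, and its residues satisfy $ab=c^2$. So $f$ does not have potential good reduction.
\end{proof}

We do not know whether the equivalence of [A] and [B] holds whenever $p\nmid d$.

\begin{thebibliography}{99}

\bibitem{BR} M. Baker and R. Rumely. \emph{Potential Theory and Dynamics on the Berkovich Projective Line}. AMS, 2010.

\bibitem{Ber} V. G. Berkovich. \emph{Spectral Theory and Analytic Geometry over non-Archimedean Fields}. AMS, 1990.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, and J. McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.}, 23:405--468, 2010.

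\bibitem{BLX} H. Blum, Y. Liu, and C. Xu. Openness of K-semistability for Fano varieties. \emph{Duke Math. J.}, 171, 2022.

\bibitem{BGR} S. Bosch, U. G\"untzer, and R. Remmert. \emph{Non-Archimedean Analysis}. Springer, 1984.

\bibitem{BH} A. Broustet and A. H\"oring. Singularities of varieties admitting an endomorphism. \emph{Math. Ann.}, 360, 2014.

\bibitem{CL} A. Chambert-Loir. Mesures et \'equidistribution sur les espaces de Berkovich. \emph{J. Reine Angew. Math.}, 595, 2006.

\bibitem{CLT} A. Chambert-Loir and A. Thuillier. Mesures de Mahler et \'equidistribution logarithmique. \emph{Ann. Inst. Fourier}, 59, 2009.

\bibitem{vdD} L. van den Dries. Lectures on the model theory of valued fields. In \emph{Model Theory in Algebra, Analysis and Arithmetic}, Lecture Notes in Math. 2111. Springer, 2014.

\bibitem{FG} C. Favre and C. Gong. Non-Archimedean techniques and dynamical degenerations. Preprint, 2024.

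\bibitem{FRL} C. Favre and J. Rivera-Letelier. Th\'eorie ergodique des fractions rationnelles sur un corps ultram\'etrique. \emph{Proc. Lond. Math. Soc.}, 100:116--154, 2010.

\bibitem{FTX} C. Favre, T. T. Truong, and J. Xie. Topological entropy of a rational map over a complete metrized field. arXiv:2208.00668.

\bibitem{Gi} W. Gignac. Equidistribution of preimages over nonarchimedean fields for maps of good reduction. arXiv:1208.5716.

\bibitem{Ja} K. Jacobs. Equidistribution of the crucial measures in non-Archimedean dynamics. arXiv:1409.4808.

\bibitem{Jou} J.-P. Jouanolou. Le formalisme du r\'esultant. \emph{Adv. Math.}, 90, 1991.

\bibitem{KT} T. Kawakami and B. Totaro. Endomorphisms of varieties and Bott vanishing. \emph{J. Algebraic Geom.}, 34, 2025.

\bibitem{Luo} Y. Luo. Trees, length spectra for rational maps via barycentric extensions, and Berkovich spaces. \emph{Duke Math. J.}, 171, 2022.

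\bibitem{MN} M. Musta\c{t}\u{a} and J. Nicaise. Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton. \emph{Algebr. Geom.}, 2, 2015.

\bibitem{PST} C. Petsche, L. Szpiro, and M. Tepper. Isotriviality is equivalent to potential good reduction for endomorphisms of $\PP^N$ over function fields. \emph{J. Algebra}, 322, 2009.

\bibitem{Ru} R. Rumely. The minimal resultant locus. arXiv:1304.1201.

\bibitem{Sch} K. Schwede. Centers of $F$-purity. \emph{Math. Z.}, 265, 2010.

\bibitem{Sei} A. Seidenberg. Differential ideals in rings of finitely generated type. \emph{Amer. J. Math.}, 89, 1967.

\bibitem{Te} M. Temkin. Metrization of differential pluriforms on Berkovich analytic spaces. In \emph{Nonarchimedean and Tropical Geometry}. Springer, 2016.

\bibitem{Wa} P. Walters. \emph{An Introduction to Ergodic Theory}. Springer, 1982.

\bibitem{Yap} J. W. Yap. On the number of small points for rational maps. arXiv:2510.12039.

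\end{thebibliography}

\end{document}
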